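\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\conv}{conv}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
In every sufficiently large dimension, we construct a closed manifold which carries a metric with Anosov geodesic flow and no focal points, but no metric of nonpositive sectional curvature. This answers in the negative a question going back to Klingenberg. The obstruction lies in the fundamental group: it contains an infinite subgroup which fixes a point whenever it acts isometrically on a Hadamard manifold.

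The subgroup comes from a complex of right-angled cells glued according to expander graphs. The cells contain a little positive curvature, placed where no trapped geodesic meets it. We thicken this complex to a Riemannian manifold with convex boundary and close it up by Ontaneda's hyperbolization.
\end{abstract}

\title{Anosov manifolds without metrics of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold. The metric is called \emph{Anosov} when its geodesic flow is uniformly hyperbolic. It has \emph{no focal points} when every nonzero Jacobi field with $J(0)=0$ satisfies $|J|'(t)>0$ for $t>0$. Negative sectional curvature implies both properties \cite{Anosov}, but neither of them forbids some positive curvature \cite{Eberlein,Gulliver,DP}.

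Klingenberg \cite{Klingenberg} showed that Anosov manifolds have no conjugate points and share the classical topological properties of negatively curved manifolds. This raised the following question: \emph{does a manifold with an Anosov metric always admit a metric of negative curvature?} It is recalled by Ceki\'c and Lefeuvre at the beginning of \cite{CL}, where the aim is to extend rigidity theory from negative curvature to the Anosov setting. The question asks whether such an extension reaches any new manifold.

\subsection{Existence of Anosov manifolds without nonpositive curvature}

By a \emph{Hadamard manifold} we mean a complete simply connected Riemannian manifold, of any dimension, with sectional curvature $K\le0$.

\begin{theorem}\label{thm:main}
There is an integer $n_0$ such that, for every $n\ge n_0$, there exists a smooth closed connected $n$-manifold $M$ with the following properties:
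\begin{enumerate}
\item $M$ carries a smooth Anosov metric without focal points;
\item $\pi_1(M)$ has an infinite finitely generated subgroup, every isometric action of which on a Hadamard manifold or on a Hilbert space has a fixed point.
\end{enumerate}
In particular, no finite cover of $M$ is homotopy equivalent to a complete Riemannian manifold of nonpositive curvature.
\end{theorem}

The closest earlier results known to us are the following:
\begin{itemize}
\item in dimensions $2$ and $3$, Klingenberg's question has a positive answer by uniformization and geometrization, and a closed $3$-manifold without focal points admits a metric with $K\le0$ \cite{IK};
\item in any dimension, several algebraic consequences of nonpositive curvature already follow from the absence of conjugate points \cite{CSch,IK};
\item the recent preprint \cite{OAI} constructs a closed $3$-manifold with a metric without conjugate points and no metric with $K\le 0$. By the first item, it has neither an Anosov metric nor a metric without focal points.
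\end{itemize}
Our $n_0$ is very large and we do not estimate it. The question remains open in low dimensions, starting with $n=4$.

\subsection{Application to rigidity problems}

Let $I^g_m$ be the X-ray transform, which integrates symmetric $m$-tensors over closed geodesics. It is \emph{s-injective} if only symmetrized covariant derivatives lie in its kernel. For Anosov metrics with $K\le0$ this is a theorem of Croke and Sharafutdinov \cite{CS}. On our manifolds that theorem applies to no metric at all, whereas the generic result of \cite{CL} does.

\begin{corollary}[of Theorem \ref{thm:main} and \cite{CL,GL,GKL}]
For $n\ge n_0$ there are closed $n$-manifolds which admit no metric of nonpositive curvature, and which carry Anosov metrics $g$ such that all the $I_m^g$ are s-injective and $g$ is locally determined, up to isometry, by its marked length spectrum.
\end{corollary}

We do not address the conjecture that $I^g_m$ is s-injective for every Anosov metric. Theorem \ref{thm:main} shows that it cannot be proved in general by deforming the metric to one of nonpositive curvature.

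\subsection{Strategy of proof, organization of the paper}

The Petersen graph can be drawn in $\R^5$ with unit edges and right angles. This configuration is extremal for nonpositive curvature: in a Hadamard manifold, if all angles are right and fourteen edges have the same length, so does the fifteenth. We perturb the metric of $\R^5$ so that the fifteenth edge becomes slightly longer. Positive curvature must appear, but it can be kept away from all the segments joining two points of the graph. This is done in \S\ref{sec:cells}, after the preliminaries of \S\ref{sec:prelim}.

In \S\ref{sec:group} we glue many such cells along their edges. The corners form expander graphs, so that an action of the fundamental group on a Hadamard manifold sees nearly right angles on average. A long chain of Petersen cells then forces two lengths to be nearly equal, although their ratio in our complex is about $\sqrt2$. A second type of cell makes this impossible unless the action has a fixed point. The use of spectral gaps in links comes from Garland \cite{Garland} and its nonlinear versions \cite{Wang,Gromov03,IN}.

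In \S\ref{sec:boundary} we thicken the complex to a manifold with convex boundary without creating further regions of positive curvature. A geodesic which meets the positive curvature of a cell cannot reach an edge in both directions, so it has just entered the manifold or is about to leave it. In \S\ref{sec:closed} we attach a negatively curved piece provided by Ontaneda \cite{Ontaneda}, and conclude by a Riccati estimate in the spirit of Gulliver \cite{Gulliver}. The idea of exploiting a failure of convexity which geodesics do not detect was suggested by the simple manifolds without convex foliations of \cite{Lam}.

\section{Technical preliminaries}\label{sec:prelim}

An inequality $K<b$ on a set refers to all tangent $2$-planes at its points. Second fundamental forms are normalized so that those of Euclidean balls are positive.

\subsection{Convex functions}

In a Hadamard manifold $X$, the maps $\log_x:=\exp_x^{-1}$ are $1$-Lipschitz, the distance is convex on $X\times X$, and each finite family $(x_i)$ has a barycenter $b$, characterized by $\sum\log_bx_i=0$. The same holds in a Hilbert space.

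Let $C$ be a compact convex set and $d_C$ the distance to it. Outside $C$, the function $d_C+d_C^2$ is strictly convex in a negatively curved Hadamard manifold, and near $C$ in any negatively curved manifold. By the Riccati equation for tubes, this is also true near a totally geodesic submanifold along which the planes spanned by a tangent and a normal vector have $K<0$. Greene and Wu \cite{GW} proved that continuous strictly convex functions are uniform limits of smooth ones with positive Hessian. Composing such an approximation with a convex smoothing of $s\mapsto\max(0,s-\delta/2)$, we obtain for each $\delta>0$ a smooth convex function $D_C$ with
\begin{equation}\label{eq:D}
\max(0,d_C-\delta)\le D_C\le d_C+d_C^2,\qquad \Hess D_C>0\ \text{ on }\{D_C>0\}.
\end{equation}
Let $\mu$ be smooth, even and convex, with $\mu(s)=|s|/2$ for $|s|\ge\delta/100$, and put
\[
\max\nolimits_\delta(s,t):=\tfrac{s+t}2+\mu(s-t),\qquad \min\nolimits_\delta(s,t):=\tfrac{s+t}2-\mu(s-t).
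\]
The Hessian of $\max_\delta(\phi,\phi')$ is a convex combination of $\Hess\phi$ and $\Hess\phi'$, plus the nonnegative form $\mu''\,(d\phi-d\phi')^2$ of rank at most one. For $\min_\delta$ this form is subtracted.

\subsection{Conformal changes}\label{ssec:conf}

If $\tilde g=e^{2\psi}g$, then for every plane $\Pi$
\begin{equation}\label{eq:confK}
e^{2\psi}\tilde K(\Pi)\le K(\Pi)-\Tr_\Pi\Hess\psi .
\end{equation}
The second fundamental form of a regular level set of $\Phi$ for $\tilde g$ is a positive multiple of the restriction of
\begin{equation}\label{eq:H}
\mc H(\Phi):=\Hess\Phi+\langle\nabla\Phi,\nabla\psi\rangle\, g.
\end{equation}
Suppose that $P=\{y=0\}$ is totally geodesic for a metric on $P\times\R^k$, and take $\psi=\Lambda\chi(x)|y|^2$ with $\chi\ge0$. Then $P$ keeps its metric and remains totally geodesic. Along $P$, the curvature of $\Pi$ drops by $2\Lambda\chi\Tr_\Pi|dy|^2$. Hence, on a compact subset of $P\cap\{\chi=1\}$, a strict upper bound for the curvature of $P$ holds for all ambient planes once $\Lambda$ is large, and planes containing a normal vector become negatively curved.

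\subsection{Collars}

We call a compact smooth domain \emph{two-convex} if its second fundamental form has at most one negative eigenvalue at each boundary point. It is known that such domains inherit upper curvature bounds in the metric sense \cite{Gromov91,ABB}. We need a smooth version of this principle.

\begin{lemma}\label{lem:collar}
Let $\Omega\subset(W,g)$ be two-convex, let $\mc O$ be a neighbourhood of the boundary points where $\Omega$ is not strictly convex, and let $\eps>0$. For all small $\delta$ there is a metric $\tilde g\ge g$ on $N=\{d_\Omega\le\delta\}$, equal to $g$ on $\Omega$ and outside $\mc O$, such that $\partial N$ is strictly convex, $\tilde K\le K+\eps$, and the distance to $\Omega$ is unchanged.
\end{lemma}

\begin{proof}
Write $g=dt^2+g_t$, where $t$ is the signed distance to $\partial\Omega$, and let $A_t=\frac12\partial_tg_t$. For $x,y$ tangent to a level,
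\begin{equation}\label{eq:gauss}
\begin{split}
R(y,\partial_t,\partial_t,y)&=-\tfrac12\partial_t^2g_t(y,y)+|A_ty|^2,\\
R(x,y,y,x)&=R^{g_t}(x,y,y,x)-\det A_t|_{x,y},
\end{split}
\end{equation}
and $R(\partial_t,y,y,x)$ is linear in $\nabla^{g_t}A_t$. If $\lambda_1\le\lambda_2\le\cdots$ are the eigenvalues of $A_0$, then in an eigenbasis
\[
\det A_0|_{x,y}=\sum_{i<j}\lambda_i\lambda_j(x_iy_j-x_jy_i)^2 .
\]
Since $\lambda_2\ge0$, this does not decrease when a nonnegative multiple of the negative part $A_0^-\geq 0$ is added to $A_0$. We may therefore pick a smooth form $B>A_0^-$ so close to $A_0^-$ that
\[
\det(A_0+sB)|_{x,y}\ge\det A_0|_{x,y}-\eps/2
\]
for orthonormal $x,y$ and $s\in[0,1]$. Let $\beta:\partial\Omega\to[0,1]$ be smooth, supported in $\mc O$, and equal to $1$ wherever $A_0$ is not positive definite. Let $\varphi$ be smooth, zero for $t\le0$, with $\varphi'''\ge0$ and $\varphi'(\delta)=1$. On $[0,\delta]$ we have $\varphi\le\delta$, $\varphi'\le1$ and $\varphi'\le\delta\varphi''$. Set
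\[
\tilde g:=dt^2+g_t+2\varphi(t)\beta^2B .
\]
The boundary $t=\delta$ has second fundamental form $A_\delta+\beta^2B$, which is positive for small $\delta$. Every plane is spanned by $\cos\theta\,\partial_t+\sin\theta\,x$ and $y$, with $x,y$ orthonormal and tangent to a level. By \eqref{eq:gauss},
\[
\tilde K-K\le-c\beta^2\varphi''\cos^2\theta+C\beta\varphi'|\cos\theta|+\eps/2+C\delta,
\]
with $c,C>0$ independent of $\delta$. The first two terms add up to at most $C^2\delta/4c$.
\end{proof}

\begin{lemma}\label{lem:funnel}
Let $N$ be compact with strictly convex boundary and $K<b$, where $b\in\R$, and let $k>0$. Its metric extends to $\widehat N=N\cup(\partial N\times[0,\infty))$, in the form $dt^2+\tilde g_t$ with strictly convex levels, so that $K<b$ everywhere and, for some $\delta,\Lambda>0$:
\begin{enumerate}
\item $K<-k^2$ on $\{t\ge\delta\}$;
\item geodesic segments contained in $\{0\le t\le\delta\}$ have length at most $1$;
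\item $\tilde g_t=\Lambda^{-2}\sinh^2(\Lambda t)\,h$ for large $t$, where $h$ is a metric on $\partial N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend the metric slightly as $dt^2+g_t$. Choose a smooth $f$ with $f=1$ on $(-\infty,0]$, $f''>0$ on $(0,\infty)$ and $f=c\sinh$ near $+\infty$. Choose a cutoff $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\tilde g_t=f(\Lambda t)^2g_{t\chi(\Lambda t)}$.

On $\{0\le\Lambda t\le s_0\}$, $s_0<1$, the shape operator is $A_t+\Lambda f'/f$, with $A_t\ge a>0$. In \eqref{eq:gauss} all terms containing $\Lambda$ lower the curvature, and the mixed terms are divided by $f$. Hence $\tilde K\le\max K+O(s_0)$, uniformly in large $\Lambda$, and we fix $s_0$ so that this is less than $b$. On $\{\Lambda t\ge s_0\}$, as $\Lambda\to\infty$, the curvature divided by $\Lambda^2$ converges uniformly to that of $ds^2+f(s)^2g_{\rm flat}$, which is bounded above by a negative constant. The shape operator there is $\Lambda f'/f+O(1)$. Finally, put $\delta=s_0/\Lambda$. Geodesics in $\{0\le t\le\delta\}$ satisfy $\ddot t\ge a(1-\dot t^2)$, which gives (2) for large $\Lambda$.
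\end{proof}

\subsection{Unions of convex sets}

Fix $\kappa>0$, and let $A$ be a compact subset of a Hadamard manifold $X$. An \emph{$\eps$-envelope} of $A$ consists of:
\begin{itemize}
\item a Hadamard manifold $X'$ with $K<-\kappa/2$, containing a neighbourhood of $A$ in $X$ as an open Riemannian submanifold;
\item a compact convex set $U\subset X'$ which contains $A$ and lies within distance $\eps$ of it;
\item a $1$-Lipschitz map $\pi:X'\to X$ equal to the identity on $A$.
\end{itemize}

\begin{lemma}\label{lem:union}
Assume $K<-\kappa/2$ on $X$. Let $A_0,\dots,A_m\subset X$ be compact convex sets with a common point $o$, such that $A_i\cap A_j\subset A_0$ for $i\ne j$. Then $A=\bigcup A_i$ has an $\eps$-envelope for every $\eps>0$. It can be chosen equivariant under a finite group of isometries preserving each $A_i$.
\end{lemma}

\begin{proof}
Take $\delta\ll\eps^2$. Put $\phi_0=D_{A_0}-\eps/2$, $\phi_i=D_{A_i}-\delta$ for $i\ge1$, and
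\[
\Phi=\min\nolimits_\delta\big(\phi_0,\min_{i\ge1}\phi_i\big),\qquad\Omega=\{\Phi\le0\}.
\]
Where two of $\phi_1,\dots,\phi_m$ are at most $\delta$, we have $\phi_0<-\eps/4$. So near each of its zeros, $\Phi$ is a smooth convex function or the regularized minimum of two such functions. These are smaller at $o$ than at that zero, so $\Phi$ has positive derivative along the ray from $o$. Thus $\Omega$ is two-convex and star-shaped.

Lemmas \ref{lem:collar} and \ref{lem:funnel} give a ball $U\supset\Omega$ and a Hadamard manifold $X'=\widehat U$. A point of $\Omega$ either belongs to a convex set $\{\phi_i\le0\}$, or satisfies $0<\phi_0\le\delta$ and enters $\{\phi_0\le0\}$ after moving a distance $O(\delta/\eps)$ towards $o$. So $U$ lies within $\eps$ of $A$. Let $\pi$ be the nearest point projection onto $U$, followed by the inclusion $U\subset X$, which is $1$-Lipschitz because $\tilde g\ge g$. For equivariance, average the functions $D_{A_i}$ and the form $B$, and take $\beta=1$.
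\end{proof}

\section{On two right-angled cells}\label{sec:cells}

A \emph{$\kappa$-cell} is a compact convex body $P$ in a Riemannian manifold, homeomorphic to a ball, together with a finite embedded graph $Z\subset P$. We require that the vertices lie on $\partial P$, that the open edges be geodesics in the interior of $P$, that any two edges at a vertex be orthogonal, and that $K=-\kappa$ near $Z$.

\subsection{The Petersen cell}

The vertices of the Petersen graph are the pairs in $\{1,\dots,5\}$, two of them being adjacent when they are disjoint. It has girth $5$ and diameter $2$, and its adjacency matrix $\mathsf A$ has eigenvalues $3,1,-2$ with multiplicities $1,5,4$. If $\mathsf J$ is the all-ones matrix, then $\mathrm{Id}+\frac12\mathsf A-\frac14\mathsf J$ is $\frac32$ times the projection onto $\ker(\mathsf A-1)$. It is thus the Gram matrix of ten points $x_v\in\R^5$, with
\[
|x_v|^2=\tfrac34,\qquad |x_v-x_w|^2=1\ \text{ if }v\sim w,\qquad |x_v-x_w|^2=2\ \text{ for other }v\neq w.
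\]
This realizes the graph as a set $Z$ with unit edges and right angles, inscribed in a ball $P$. Let $\mc C$ be the union of the sets $\conv(e\cup e')$ over all pairs of edges.

\begin{lemma}\label{lem:half}
For every $x\in(\mc C\cup\partial P)\setminus Z$ there are affine functions $\xi,\lambda$ vanishing at $x$ such that $\lambda<0$ on $Z\cap\{\xi=0\}$.
\end{lemma}

\begin{proof}
Points of $\partial P\setminus Z$ lie outside $\conv Z$, and for them the claim is clear. We next show that each $\conv(e\cup e')$ is a simplex and a face of $\conv Z$. If $\sum c_v=0$, then $|\sum c_vx_v|^2=|c|^2+\frac12\langle\mathsf Ac,c\rangle$. This is positive for $c\ne0$ supported on $e\cup e'$, since these vertices induce a disjoint union of paths. So they are affinely independent.

A function $f$ on the vertices extends affinely if $\mathsf Af-f$ is constant. This holds for the indicator function of the complement of a pentagon, so pentagons span faces, which are simplices by the same computation. Two edges which do not lie on a common pentagon are, up to symmetry, $\{23,45\}$ and $\{24,35\}$. They are exposed by the function equal to $0$ on them, to $3$ on $25$ and $34$, and to $1$ elsewhere, for which $\mathsf Af-f=2$.

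Now let $x\in\mc C\setminus Z$, and let $\tau$ be the smallest face containing $x$. It is a simplex with two to four vertices, so $Z\cap\tau$ is a forest. Pick a vertex of degree at most one in this forest. Choose $\xi$ positive at that vertex, negative at the other vertices of $\tau$, and zero at $x$. Then $Z\cap\tau\cap\{\xi=0\}$ contains at most one point, and this point is not $x$. Choose $\lambda_1$ negative there and zero at $x$. Choose $\lambda_0$ zero on $\tau$ and negative on $\conv Z\setminus\tau$. Then $\lambda=\lambda_1+T\lambda_0$ works for large $T$.
\end{proof}

\begin{proposition}\label{prop:petersen}
There is $C_0>0$ with the following property. For all small $\kappa>0$, all $\ell\in[1,2]$ and all $\ell'\in[\ell,\ell+\kappa]$, there is a metric making $(P,Z)$ a $\kappa$-cell with one edge of length $\ell'$ and fourteen of length $\ell$. Moreover, for some compact set $\mc B\subset\operatorname{int}P\setminus Z$:
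\begin{enumerate}
\item $K<C_0\kappa$ on $P$, and $K<-\kappa/2$ on the closure of $P\setminus\mc B$;
\item geodesic segments in $P$ have length less than $4$, and those with both ends on $Z$ do not meet $\mc B$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work with $\ell=1$, curvature $-\eps$ and a special edge of length $1+s\eps$, where $s\in[0,1]$. The statement follows by taking $\eps=\kappa\ell^2$ and scaling.

Near each vertex, take the metric of curvature $-\eps$ whose normal coordinates are the Euclidean ones. Given an edge, map neighbourhoods of its two ends isometrically into hyperbolic space, written in Fermi coordinates along an axis. We do so in such a way that the edge goes to the axis, its ends are at the prescribed distance, and the two maps depend smoothly on $(\eps,s)$ and equal the same rigid motion for $\eps=0$. Interpolate between the two maps with a cutoff along the edge, and pull back the hyperbolic metric. After a further cutoff we obtain a smooth family of metrics $g^0_{\eps,s}$ near $P$. It is Euclidean for $\eps=0$, and has the required geometry on a fixed open neighbourhood $\mc U$ of $Z$.

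The first variation of curvature at the Euclidean metric, on a plane with orthonormal basis $x,y$, is
\[
\dot K(h)=-\tfrac12\big(\partial_x^2h(y,y)+\partial_y^2h(x,x)-2\partial_x\partial_yh(x,y)\big).
\]
For affine $\xi,\lambda$ and $h=\alpha(\xi)\beta(\lambda)\,d\xi^2$, this equals
\begin{equation}\label{eq:wedge}
\dot K(h)=-\tfrac12\,\alpha(\xi)\,\beta''(\lambda)\,\big(d\xi\wedge d\lambda(x,y)\big)^2 .
\end{equation}
Fix a point of $(\mc C\cup\partial P)\setminus\mc U$ and a plane at this point. The conclusion of Lemma \ref{lem:half} is stable under small changes of $\xi,\lambda$, so we may assume that $d\xi\wedge d\lambda$ does not vanish on the plane. Take $\alpha\ge0$ with $\alpha(0)>0$ and small support. Take $\beta$ convex, with $\beta''(0)>0$, and zero on $(-\infty,-c]$ for a small $c>0$. Then $h$ vanishes near $Z$, and \eqref{eq:wedge} is nonpositive everywhere and negative on the given plane.

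By compactness, there is a finite positive combination $h_1$ of such tensors for which the metrics $g^0_{\eps,s}+\eps h_1$ satisfy $\partial_\eps K|_{\eps=0}\le-1$ on $\mc C\cup\partial P$, for all $s$. For small $\eps$ they have $K=O(\eps)$ on $P$, and $K<-\eps/2$ on the closure of a fixed open neighbourhood $\mc V$ of $\mc C\cup\partial P$. Put $\mc B=P\setminus\mc V$. The ball $P$ stays strictly convex, and its geodesics converge to straight segments as $\eps\to0$. These have length at most $\sqrt3<2$, and lie in $\mc C$ if their ends are on $Z$. This proves (2).
\end{proof}

\subsection{The theta cell}

Let $\Theta$ be the graph in which two vertices $p,p'$ are joined by one path $p\,c\,p'$ with two edges, and by one hundred paths $p\,z_i\,z_i'\,p'$ with three edges.

\begin{proposition}\label{prop:theta}
For small $\kappa$ there is a $\kappa$-cell of constant curvature $-\kappa$ with graph $\Theta$, in which $cp$ and $cp'$ have length $1$ and all other edges have the same length $L\in(1,2)$.
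\end{proposition}

\begin{proof}
In a totally geodesic plane of the hyperbolic space $\HH^{102}$ of curvature $-\kappa$, draw a triangle $pcp'$ with a right angle at $c$ and legs of length $1$. Let $\nu$ be a unit vector of this plane at $p$, orthogonal to $pc$. For small $t$, choose orthonormal vectors $u_i=t\nu+u_i^\perp$, $1\le i\le100$, depending continuously on $t$, with $u_i^\perp$ normal to the plane. Put $z_i=\exp_p(Lu_i)$, and let $z'_i$ be its image under the reflection exchanging $p$ and $p'$.

It remains to arrange that $d(z_i,z_i')=L$ and that the angle at $z_i$ is right. These two equations do not depend on $i$, and depend smoothly on $\kappa\ge0$. For $\kappa=0$ they read $\sqrt2(1\pm Lt)=L$ and $t/\sqrt2=0$. The implicit function theorem gives solutions $(t,L)$ near $(0,\sqrt2)$. For $\kappa=0$ the points are among the vertices of a box, so for small $\kappa$ they are in strictly convex position in Klein coordinates. In those coordinates, let $P$ be the intersection of a fixed large ball with one ball through each vertex, containing the other vertices in its interior.
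\end{proof}

\section{A group with the fixed point property}\label{sec:group}

From now on $\kappa$ is fixed, so small that \S\ref{sec:cells} applies and
\begin{equation}\label{eq:kappa}
10\,(C_0+1)\,\kappa\le\sqrt\kappa/8 .
\end{equation}

\subsection{Construction of the complex}

Choose $1=\ell_0<\dots<\ell_J=L$ with $\ell_{j+1}\le\ell_j+\kappa$. An edge of length $\ell_j$ is said to have \emph{type} $j$. For $j<J$, let $(P_j,Z_j)$ be the Petersen cell with fourteen edges of type $j$ and one of type $j+1$. Let $(P_J,Z_J)$ be the theta cell, whose edges have types $0$ and $J$.

Let $G=\mathrm{SL}_2(\mathbb F_q)$, where $q$ is a large prime, and $S_j=G\times\{j\}$. Consider a bouquet with vertex $o$ whose oriented loops of length $\ell_j$ are indexed by $S_j$, the reverse of $(g,j)$ being $(-g,j)$. Put $Q=\lceil(\log q)^2\rceil$. For each $\alpha\in\{1,\dots,Q\}$ and each oriented edge $e$ of each $Z_j$, we shall choose $a_{\alpha,e}\in G$, changing sign when $e$ is reversed. For all $j$, $\alpha$ and $g\in G$, attach a copy of $P_j$ to the bouquet by sending $e$ to the loop
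\[
s_e=(g\,a_{\alpha,e},\ \text{type of }e).
\]
Call the resulting space $Y$. We write $\E$ for the average over $(g,\alpha)$, that is, over the copies of a given $P_j$. Each $s_e$ is uniformly distributed among the oriented loops of its type.

A \emph{corner} is a vertex of one of the attached cells. It determines the set of oriented loops $s_e$, where $e$ starts at that vertex.

\begin{lemma}\label{lem:random}
Given $\eta>0$, one can choose $q$ and the $a_{\alpha,e}$ so that:
\begin{enumerate}
\item if $e\ne e'$ start at the same vertex of some $Z_j$, and $u,u'$ are Hilbert space valued functions on the oriented loops of the corresponding types, with means $\bar u,\bar u'$, then
\begin{equation}\label{eq:exp}
\big|\E\langle u(s_e),u'(s_{e'})\rangle-\langle\bar u,\bar u'\rangle\big|\le\eta\,\big(\E|u(s_e)|^2\;\E|u'(s_{e'})|^2\big)^{1/2};
\end{equation}
\item the oriented loops at a corner are distinct, two corners share at most one of them, and no three corners pairwise share three different ones.
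\end{enumerate}
\end{lemma}

\begin{proof}
Choose the $a_{\alpha,e}$ uniformly and independently, subject to the sign rule. Property (1) holds if the average of the right translations by $a_{\alpha,e}^{-1}a_{\alpha,e'}$ has norm at most $\eta$ on mean zero functions on $G$. As in the Alon--Roichman theorem \cite{AR}, the matrix Hoeffding inequality \cite{Tropp} bounds the probability of failure by $2|G|e^{-Q\eta^2/8}$. This tends to $0$, and the number of pairs $e,e'$ does not depend on $q$.

A failure of (2) gives a cycle of $k\le3$ distinct corners, hence a relation
\[
\prod_{i=1}^ka_{\alpha_i,e_i}^{-1}a_{\alpha_i,e_i'}=1,
\]
where $e_i\ne e_i'$ start at the same vertex. We claim that the left-hand side is, up to sign, a nontrivial word in the independent variables. Otherwise its abelianization vanishes. As the graphs have no triangles, all the $\alpha_i$ are then equal and all the edges start at one vertex. A cancellation would now mean $e_i'=e_{i+1}$, which forces the two consecutive corners to coincide. So the word is reduced, proving the claim.

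Since $\mathrm{PSL}_2(\mathbb Z)$ contains free groups, the condition that such a word equals $\pm1$ is a proper algebraic condition on a power of $\mathrm{SL}_2$. Its probability is therefore $O(1/q)$, uniformly for words of length at most $6$. There are $O(Q^3)$ relations to exclude, so (2) also holds with probability tending to $1$.
\end{proof}

\subsection{Fixed points}

\begin{proposition}\label{prop:fixed}
If $\eta$ is small enough in terms of $J$, every isometric action of $\pi_1(Y)$ on a Hadamard manifold or Hilbert space $X$ has a fixed point.
\end{proposition}

Given such an action, define
\[
E_j(x):=\frac1{|G|}\sum_{s\in S_j}d(x,sx)^2,\qquad m_j(x):=\frac1{|G|}\sum_{s\in S_j}\log_x(sx).
\]
The function $E_j$ is convex, and $\nabla E_j=-4m_j$ because $S_j$ is closed under inversion. A point $x$ and an attached cell determine a configuration $f(v)=\gamma_vx$, indexed by the vertices of the cell, where $\gamma_w=\gamma_vs_e$ for each edge $e$ from $v$ to $w$. We put $u_{vw}=\log_{f(v)}f(w)$. This is the image of $\log_x(s_ex)$ under $\gamma_v$, so \eqref{eq:exp} controls the inner products of these vectors at each vertex.

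\begin{lemma}\label{lem:A}
Let $j<J$. If $E_j(x)\le1$ and $|m_j(x)|\le\eta$, then $E_{j+1}(x)\le1+C\sqrt\eta$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
The special edge lies on a pentagon, so at every point of $X$
\begin{equation}\label{eq:16}
E_{j+1}\le16E_j .
\end{equation}
Put $F_v=\sum_{w\sim v}u_{vw}$ and $e_v=\sum_{w\sim v}|u_{vw}|^2$. Of any two edges at least one has type $j$, so \eqref{eq:exp} gives
\begin{equation}\label{eq:F}
\E\big(|F_v|^2-e_v\big)=O(\eta).
\end{equation}
Let $b$ be the barycenter of the configuration, and set
\[
y_v=\log_bf(v),\quad n_v=\log_{f(v)}b,\quad \mc E=\tfrac12\sum_v e_v,\quad V=\sum_v|y_v|^2=\sum_v|n_v|^2 .
\]
For an edge $vw$ we have $|u_{vw}-n_v|^2\le|n_w|^2$. Adding the same inequality with $v,w$ exchanged, and summing over edges, we get $\sum\langle F_v,n_v\rangle\ge\mc E$. Therefore
\begin{equation}\label{eq:key}
\sum_v|F_v-2n_v|^2+2(\mc E-2V)\le\sum_v\big(|F_v|^2-e_v\big).
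\end{equation}
Since $\sum y_v=0$, only the eigenvalues $1$ and $-2$ of $\mathsf A$ occur in $y$. Thus
\[
\mc E-2V=\sum_{\text{edges }vw}\big(|u_{vw}|^2-|y_v-y_w|^2\big)+\tfrac13|\mathsf Ay-y|^2,
\]
and every term on the right is nonnegative. By \eqref{eq:F} and \eqref{eq:key}, each of these terms and each $|F_v-2n_v|^2$ has mean $O(\eta)$. Also $\E V\le\frac12\E\mc E\le15$.

Put $\varrho_v=\E|y_v|^2$. By Cauchy--Schwarz we obtain two expressions for $\E e_v$:
\begin{align*}
\E e_v&=\E|F_v|^2+O(\eta)=4\varrho_v+O(\sqrt\eta),\\
\E e_v&=\E\sum_{w\sim v}|y_v-y_w|^2+O(\eta)=\varrho_v+\sum_{w\sim v}\varrho_w+O(\sqrt\eta).
\end{align*}
Hence $(\mathsf A-3)\varrho=O(\sqrt\eta)$. So $\varrho_v$, and with it $\E e_v$, is independent of $v$ up to $O(\sqrt\eta)$. But $\E e_v$ equals $2E_j(x)+E_{j+1}(x)$ at the ends of the special edge, and $3E_j(x)$ at the other vertices.
\end{proof}

\begin{lemma}\label{lem:B}
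Let $\eta\le10^{-3}$. If $E_J(x)\le1$ and $|m_J(x)|\le\eta$, there is a point $x'$ with $E_0(x')\le4/5$ and $d(x,x')^2\le E_0(x)$.
\end{lemma}

\begin{proof}
We use the theta cells, normalized by $f(c)=x$. Let $\bar u$ and $\bar u'$ be the averages over $i$ of $u_{pz_i}$ and $u_{p'z_i'}$. By \eqref{eq:exp}, both have mean square at most $\frac1{100}+2\eta$. The distance lies above its first order expansion at $(f(p),f(p'))$. Averaging over $i$ gives
\[
d(f(p),f(p'))\le\frac1{100}\sum_id(f(z_i),f(z_i'))+|\bar u|+|\bar u'|,
\]
and hence $\E\,d(f(p),f(p'))^2\le(5/4)^2$.

Now $f(p)=sx$ and $f(p')=s'x$, where $s,s'\in S_0$ label the edges starting at $c$. Let $b$ be the barycenter of $(sx)_{s\in S_0}$. Applying \eqref{eq:exp} to the mean zero function $s\mapsto\log_b(sx)$, we find
\[
\E\,d(sx,s'x)^2\ge\E|\log_b(sx)-\log_b(s'x)|^2\ge2(1-\eta)\,\E\,d(b,sx)^2 .
\]
So $\E\,d(b,sx)^2\le4/5$. The midpoint $x'$ of $x$ and $b$ satisfies
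\[
d(x',sx')\le\tfrac12\big(d(b,sx)+d(b,s^{-1}x)\big),
\]
whence $E_0(x')\le4/5$. Finally $d(x,b)^2\le E_0(x)$, by convexity of $d(x,\cdot)^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fixed}]
If $E_j(x)\le1$, a minimizer of $E_j+4\eta\,d(x,\cdot)$ lies within $1/4\eta$ of $x$, and satisfies $E_j\le1$ and $|m_j|\le\eta$. Start from any point $x$ with $E_0(x)>0$. Alternate this operation with Lemma \ref{lem:A} for $j=0,\dots,J-1$, and then with Lemma \ref{lem:B}, rescaling $X$ each time. Since $\sqrt{E_0}$ is $2$-Lipschitz, we reach a point $x'$ with
\[
E_0(x')\le\tfrac45(1+C\sqrt\eta)^JE_0(x),\qquad d(x,x')\le C(J,\eta)\sqrt{E_0(x)}.
\]
For small $\eta$ the first factor is less than $1$. Iteration yields a Cauchy sequence whose limit is a zero of $E_0$. By \eqref{eq:16} it is fixed by all the generators.
\end{proof}

\section{Manifolds with boundary}\label{sec:boundary}

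We fix $Y$ as in Proposition \ref{prop:fixed}. Call a compact connected Riemannian manifold $N$ with strictly convex boundary \emph{admissible} if it has a compact subset $\mc B$ such that:
\begin{itemize}
\item[(a)] $K<C_0\kappa$ on $N$, and $K<-\kappa/4$ on the closure of $N\setminus\mc B$;
\item[(b)] no unit speed geodesic $\gamma:[-4,4]\to N$ has $\gamma(0)\in\mc B$.
\end{itemize}

\begin{proposition}\label{prop:thick}
The space $Y$ embeds in an admissible manifold in such a way that the loops of the bouquet are geodesic loops.
\end{proposition}

\subsection{The ambient manifold}

Let $I$ consist of the oriented loops together with some \emph{private} indices for each corner. Their number is chosen so that the set $\sigma$ of all indices of a corner has as many elements as its cell has dimensions. We identify the corner with $\sigma$. By Lemma \ref{lem:random}(2), the subsets of these sets form a flag complex $\Delta$ on $I$: indices which are pairwise adjacent span a simplex.

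Let $\HH^I$ be hyperbolic space of curvature $-\kappa$, with origin $o$ and coordinate subspaces $\HH^\sigma$. Place a neighbourhood of each corner in its $\HH^\sigma$, with its edges along the corresponding positive half-axes. Along each loop, attach a hyperbolic tube to a small ball about $o$. This requires an isometry between the normal spaces at the two ends of the loop. Parallel transport in the cells prescribes it on a family of subspaces, which are mutually orthogonal at both ends by Lemma \ref{lem:random}(2). These subspaces miss the private directions of the other corners. So the isometry exists, and we can choose it so that the result is oriented.

We now have an oriented hyperbolic manifold which contains a neighbourhood of $Z$ in each cell as a totally geodesic immersed submanifold. Its normal bundle is orientable, hence trivial, as the neighbourhood retracts to a graph. In normal exponential coordinates $(x,y)$ the metric is invariant under $y\mapsto-y$. Using a cutoff in $x$, extend it over the rest of the slightly enlarged cell by the product metric. The symmetry persists, so the cell is totally geodesic. Finally apply \S\ref{ssec:conf}, with $\chi=0$ near $Z$ and $\chi=1$ wherever the metric is not hyperbolic.

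After shrinking, this gives a Riemannian manifold $W\supset Y$, hyperbolic near the bouquet. It satisfies (a) with $-\kappa/2$ in place of $-\kappa/4$, where $\mc B$ is the part lying over the sets of Proposition \ref{prop:petersen}. The functions \eqref{eq:D} are available near each cell and each loop.

Fix a compact hyperbolic neighbourhood $\mc O$ of the bouquet, so small that no geodesic segment of a cell with both ends in $\mc O$ meets $\mc B$. Fix a small $r_0>0$ such that $B(o,4r_0)\subset\mc O$ is a ball of $\HH^I$. Put $Y_o=Y\cap\bar B(o,3r_0)$. This is a union of convex sets $P_\sigma\subset\HH^\sigma$. Since $r_0$ is small, each $P_\sigma$ contains the part of $\bar B(o,3r_0)$ in the orthant spanned by its edges. Two of them meet in $\{o\}$ or in a segment of a loop.

\subsection{A model near the vertex}

\begin{lemma}\label{lem:vertex}
For every $\eps>0$, the set $Y_o\subset\HH^I$ has an $\eps$-envelope.
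\end{lemma}

\begin{proof}
\emph{1. Coordinate subspaces.} For any flag complex $\Delta$ on a finite set $I$, put
\[
O=\bigcup_{\sigma\in\Delta}\HH^\sigma\cap\bar B(o,3r_0).
\]
We show by induction on $|I|$ that $O$ has $\eps$-envelopes equivariant under the coordinate reflections. For $|I|=1$ there is nothing to prove. Remove an index $i$, and let $(X,U,\pi)$ be an $\eps'$-envelope of the set $O'$ associated with the remaining indices. Consider
\[
X_1=\big(X\times\R,\ g_X+f^2ds^2\big),\qquad f=\cosh\big(\sqrt\kappa\,d(o,\cdot)\big).
\]
Hessian comparison gives $\Hess f\ge\kappa f/\sqrt2$. By the curvature formula for warped products \cite{BO}, $X_1$ is a Hadamard manifold with $K<-\kappa/2$. The same construction applied to $\HH^{I\setminus i}$ gives $\HH^I$. As $O'$ is star-shaped, $X_1$ contains a neighbourhood of $O$ in $\HH^I$. The map $\pi\times\mathrm{id}:X_1\to\HH^I$ is $1$-Lipschitz.

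Let $C\subset U$ be the set fixed by the reflections in the indices not adjacent to $i$. Put
\[
A_0=U\times\{0\},\qquad A_1=(C\times\R)\cap\bar B(o,3r_0).
\]
Both sets are convex. For $A_1$, this follows from $\langle\nabla d_C,\nabla f\rangle\ge0$, which holds since $o\in C$ and makes $d_C$ convex on $X_1$. Their union contains $O$. A point of $C$ is within $\eps'$ of a point of some $\HH^\sigma\cap O'$, and the reflections defining $C$ move the latter by at most $2\eps'$. It is therefore within $O(\eps')$ of $\HH^{\sigma'}$, where $\sigma'$ is the set of neighbours of $i$ in $\sigma$. Since $\Delta$ is flag, $\sigma'\cup\{i\}\in\Delta$. So each of $A_0,A_1$ lies within $O(\eps')$ of its intersection with $O$. By convexity this remains true in an envelope of $A_0\cup A_1$, and Lemma \ref{lem:union} completes the induction.

\emph{2. The cells.} Take an equivariant $\eps'$-envelope $(X,U,\pi)$ of $O$ for our complex $\Delta$. The fixed set of each coordinate reflection is a totally geodesic hypersurface of $X$, and bounds two convex half-spaces. Let $A_0$ be the set of points of $U$ which are fixed by all private reflections and lie in the closed positive half-space of every oriented loop. It is convex. By the argument above, it lies within $O(\eps')$ of the union of the truncated orthants spanned by the edges at the corners, and this union is contained in $A_0\cap Y_o$. As $P_\sigma\cap P_{\sigma'}\subset A_0$, we conclude by applying Lemma \ref{lem:union} to $A_0$ and the $P_\sigma$.
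\end{proof}

\subsection{Proof of Proposition \ref{prop:thick}}

We look for a two-convex domain which is a neighbourhood of $U$ near $o$, and a union of thin tubes about the cells and loops far from $o$. The tubes have to narrow in between, and a small conformal change will pay for this.

\emph{1. Gluing.} We refer to cells and loops as \emph{pieces}. They are immersed, and different sheets are treated as different pieces. Near $o$, the pieces are the $P_\sigma$ and the initial segments $a$ of the oriented loops. They lie in coordinate subspaces, and each $P_\sigma$ lies in a half-space whose boundary crosses its edges transversally at $o$. Hence $d(y,C\cap C')\le c\,d(y,y')$ for points $y,y'$ of two pieces $C,C'$. Because $\pi$ is $1$-Lipschitz and the pieces are convex, this also holds in any envelope of $Y_o$. So there is $c_1\ge1$, independent of the envelope, such that
\begin{equation}\label{eq:sep}
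d_{C\cap C'}\le c_1(d_C+d_{C'}).
\end{equation}
The same is true along the loops in $W$.

Put $T=12c_1+1$ and $r_1=r_0/4c_1$. We shall choose small constants $\tau$, $\eps_1$ and $\delta$, in this order. Before choosing $\delta$, fix an $\eps$-envelope $(X,U,\pi)$ of $Y_o$ with $\eps=\eps_1r_0/20$. Write $r=d(o,\cdot)$. Take the union of $\{r<3r_0/2\}\subset X$ with a thin neighbourhood of $Y\cap\{r<2r_0\}$. Glue it to a thin neighbourhood of $Y\cap\{r>7r_0/4\}$ in $W$ along their common part. We work in the resulting manifold.

\emph{2. The domain.} Let $\zeta$ be smooth and convex, with $\zeta(s)=\max(s,0)$ for $|s|\ge1$. Define the radius
\[
\rho=\delta+\eps_1\delta\,\zeta\big((r_0-r)/\delta\big),
\]
which equals $\delta$ for $r\ge r_0+\delta$. Put $\phi_U=D_U-\eps$, put $\phi_a=D_a-T\rho$ for loops $a$, and put $\phi_P=D_P-\rho$ for cells $P$. Outside $\{r<3r_0/2\}$ these last functions are only needed near their pieces, and are taken to be $+\infty$ elsewhere. Let
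\[
\Phi=\max\nolimits_\delta\Big(\phi_U,\ \min\nolimits_\delta\big(\min_a\phi_a,\ \min_P\phi_P\big)\Big).
\]
For small $\delta$, the term $\phi_U$ plays no role near $Y\cap\{3r_0/2\le r\le2r_0\}$, and we omit it for larger $r$.

Consider a point where $|\Phi|\le\delta/100$. Call one of the three arguments \emph{active} if $\Phi$ is not locally independent of it. Active arguments have absolute value at most $\delta/10$. If one of the last two is active, both are at least $-\delta/10$.

Suppose that $r\le r_0/2$. The point lies within $3\eps$ of $Y_o$, and $\rho\ge\delta+10\eps$. So some $\phi_P$ is less than $-\delta$, and only $\phi_U$ is active. Suppose instead that $r>r_0/2$. If $\eps_1,\delta$ are small, \eqref{eq:sep} shows that at most one $\phi_a$ is $\le\delta$. If two of the $\phi_P$ are $\le\delta$, it shows that the two cells share a loop $a$ with $d_a\le6c_1\rho$. Then $\phi_a\le-\delta$, and the last argument is not active.

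Hence $\Phi$ is smooth near this point, and involves at most $\phi_U$, one $\phi_a$ and one $\phi_P$. Choose a regular value $c\in(0,\delta/100)$. Let $\Omega$ be the component of $\{\Phi\le c\}$ containing $Y$. It is a compact smooth domain.

\emph{3. The conformal change.} Let $w_a$ be the point of the initial segment $a$ with $r=r_0$. By \eqref{eq:sep}, the balls $B(w_a,r_1)$ are disjoint, and only $U$ and pieces containing $w_a$ can be active in $B(w_a,r_1)$. In this ball, write $t=d(w_a,\cdot)$ and put $\psi=F(t)$, where
\[
F'(t)=\frac{\tau\,\chi(t)\,t}{\delta^2+t^2},\qquad F(r_1)=0 .
\]
Here $\chi$ is a fixed cutoff, equal to $1$ near $0$ and to $0$ near $r_1$. Put $\psi=0$ outside these balls, so that $\psi\le0$ everywhere. Hessian comparison gives
\[
\Tr_\Pi\Hess\psi\ge\min(F''+F'/t,\ 2F'/t)\ge-C\tau,
\]
with $C$ depending only on $\chi$. By \eqref{eq:confK}, we can fix $\tau$ so that $e^{2\psi}g$ has $K<-\kappa/4$ in the balls. The loops remain geodesics, since $\nabla\psi$ is tangent to them.

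\emph{4. Two-convexity.} We use the form $\mc H$ of \eqref{eq:H}. Let $\phi=D_C-B\rho$, with $B\in\{1,T\}$, be active at a point $x$. Since $D_C$ and $r$ are convex,
\begin{equation}\label{eq:hess}
\Hess\phi\ge-T\eps_1\delta^{-1}\zeta''(s)\,dr^2,\qquad s=(r_0-r(x))/\delta .
\end{equation}
Suppose that $x\in B(w_a,r_1)$. At $x$, the gradient of $\phi$ is that of the convex function $D_C+B\eps_1\zeta'(s)(r-r_0)$, which vanishes at $w_a$. As $\zeta-s\zeta'\ge0$, we get
\begin{equation}\label{eq:radial}
t\,\partial_t\phi(x)\ge\phi(x)+B\delta+B\eps_1\delta\big(\zeta(s)-s\zeta'(s)\big)\ge\delta/2 .
\end{equation}
Similarly $\partial_t\phi_U\ge0$ where $\phi_U$ is active. Thus $\mc H(\phi_U)\ge0$, and $\mc H(\phi)\ge0$ unless $|r-r_0|\le\delta$.

Suppose that $|r-r_0|\le\delta$ and that some $\phi_a$ is active. Then $t\le9T\delta$. By \eqref{eq:hess} and \eqref{eq:radial}, each active tube function satisfies
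\[
\mc H(\phi)\ge\frac1\delta\Big(\frac{\tau}{2(1+81T^2)}-T\eps_1\max\zeta''\Big)g\ge0,
\]
provided that $\eps_1$ is small in terms of $\tau$ and $T$.

Now $\mc H(\Phi)$ is bounded below by a convex combination of the forms $\mc H$ of the active functions, minus the rank one term coming from $\min_\delta$. If some $\phi_a$ is active, this is the only negative term. If none is, this term is absent and the only negative one is a multiple of $dr^2$. So $\Omega$ is two-convex for $e^{2\psi}g$.

\emph{5. Conclusion.} For small $\delta$, only one $\phi_P=D_P-\delta$ is active outside the interior of $\mc O$, and $\partial\Omega$ is strictly convex there. Lemma \ref{lem:collar} gives a manifold $N\supset\Omega$ with strictly convex boundary which satisfies (a). Outside $\mc O$ it is an $O(\delta)$-neighbourhood of the cells in $W$, with unchanged metric.

If (b) failed for a sequence $\delta\to0$, a limit would be a geodesic of $W$ through a point of $\mc B$ in a Petersen cell. In each direction it would stay in the cell until it reaches $\mc O$, or for time $4$. This contradicts Proposition \ref{prop:petersen}(2) and the choice of $\mc O$. \qed

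\section{Closed manifolds}\label{sec:closed}

\subsection{Preliminary remarks}

Ontaneda proves the following statement on the way to \cite[Theorem A]{Ontaneda}, by smoothing the strict hyperbolization of a manifold with a cone point of link $\Sigma$. In that theorem $\Sigma$ is almost flat, but this serves only to ensure that the Whitehead group vanishes and to attach a cusp; see also \cite{Belegradek}.

\begin{theorem}[Ontaneda]\label{thm:ont}
Let $(\Sig,h)$ be a closed connected Riemannian manifold which bounds a smooth compact manifold, and assume that $\mathrm{Wh}(\pi_1\Sigma)=0$. For arbitrarily large $R$, there is a compact Riemannian manifold $V$ with $K<0$ and nonempty boundary, each component of which has a collar isometric to $([R,R+1]\times\Sigma,\ ds^2+\sinh^2(s)\,h)$, the boundary being $\{s=R\}$.
\end{theorem}

To control the Whitehead group of the boundary, we first raise the dimension.

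\begin{lemma}\label{lem:stab}
Let $N$ be admissible and $d\ge3$. Then $N$ is a totally geodesic submanifold of an admissible $N'$ of dimension $\dim N+d$, such that $\partial N'$ is connected and $\pi_1(\partial N')\cong\pi_1(N')$.
\end{lemma}

\begin{proof}
Enlarge $N$ by a thin collar $\{0\le t\le t_0\}$, and extend $\mc B$ along the collar lines. On the product with $\R^d$ take $e^{2\Lambda|y|^2}(g+dy^2)$. By \S\ref{ssec:conf}, (a) holds near $N\times\{0\}$ for large $\Lambda$. Let $\varphi$ be smooth, zero for $t\le0$, with $\varphi''>0$ for $t>0$. Put
\[
N'=\{\varphi(t)+|y|^2\le\delta\}.
\]
The defining function is convex for the product metric, strictly so where $t>0$. The conformal factor adds $4\Lambda|y|^2$ times the metric in \eqref{eq:H}. So $\partial N'$ is strictly convex. Property (b) persists for small $\delta$ by compactness. Finally $N'$ retracts onto $N$, and removing the codimension $d$ submanifold $\{y=0\}$ from $\partial N'$ leaves a space homotopy equivalent to $N\times\mathbb S^{d-1}$.
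\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Proposition \ref{prop:thick} and Lemma \ref{lem:stab}, in every large dimension $n$ there is an admissible $N\supset Y$ with $\partial N$ connected and $\pi_1(\partial N)\cong\pi_1(N)$. Put $k=\sqrt\kappa/2$. Let $\widehat N$, $\delta$, $\Lambda$, $h$ be given by Lemma \ref{lem:funnel} with $b=C_0\kappa$, and let $N_\delta=N\cup\{t\le\delta\}$.

\emph{1. The Riccati estimate.} Along a geodesic ray, let $u$ be the smallest principal curvature of the spheres centred at its initial point. It starts from $+\infty$. Up to the first conjugate point, where it would tend to $-\infty$, it satisfies almost everywhere
\[
u'\ge-u^2-\max K .
\]
As long as $u>0$, the function $\min(u,k)$ does not decrease where $K\le-k^2$. Elsewhere in $\widehat N$ it decreases at rate at most $(C_0+1)\kappa$.

Since the levels of $t$ are convex, a geodesic of $\widehat N$ meets each of $N$ and $N_\delta$ in an interval. By (b), it can meet $\mc B$ only within time $4$ of entering or leaving $N$. So it spends time at most $8+2=10$ where $K\le-k^2$ fails. By \eqref{eq:kappa},
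\begin{equation}\label{eq:loss}
\min(u,k)\ \text{ decreases by at most }k/4\text{ during a visit to }N_\delta .
\end{equation}

\emph{2. Closing up.} In $\widehat N$ we thus have $u\ge3k/4$ along every ray. There are no conjugate points, and in the universal cover, radial projection onto a sphere contracts exponentially with the distance to it. Geodesics therefore diverge exponentially, and the universal cover is Gromov hyperbolic \cite[III.H.1.26]{BH}. It is also contractible, and $\pi_1(N)$ acts freely and cocompactly on the convex preimage of $N$. So $\pi_1(\partial N)$ is a torsion-free hyperbolic group, and its Whitehead group vanishes \cite{BLR}.

Apply Theorem \ref{thm:ont} to $(\partial N,h)$. Take $R$ so large that Lemma \ref{lem:funnel}(3) holds near $t=R/\Lambda$, and that $R/\Lambda\ge\delta+1/k$. Multiply the metric of $V$ by $\Lambda^{-2}$, and glue a copy of $N\cup\{t\le R/\Lambda\}$ to each boundary component. Let $M$ be a component of the result containing a copy of $N$. It is a smooth closed Riemannian $n$-manifold.

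\emph{3. The geodesic flow.} Choose $k_1\in(0,k/2)$ with $K\le-k_1^2$ on $V$. We claim that $u\ge k_1$ along every ray of $M$. This inequality is preserved outside the copies of $N_\delta$. Until the ray first meets $V$, it follows from the estimate in $\widehat N$. A ray going from $V$ to a copy of $N_\delta$ spends time at least $1/k$ in curvature $\le-k^2$, and so arrives with $u\ge k\tanh1>3k/4$. By \eqref{eq:loss}, $u\ge k/2$ throughout that visit. This proves the claim.

Consequently $M$ has no focal points. Letting the initial point recede to infinity, we find that the unstable and stable solutions of the Riccati equation are $\ge k_1$ and $\le-k_1$ respectively. The two Green bundles are therefore transverse, and the flow is Anosov by Eberlein's criterion \cite{Eberlein}. This proves (1).

\emph{4. The fundamental group.} Let $\Gamma$ be the image of $\pi_1(Y)$ in $\pi_1(M)$. In the absence of conjugate points, geodesic loops are not null-homotopic and $\pi_1(M)$ is torsion-free. So $\Gamma$ is infinite. It has the fixed point property by Proposition \ref{prop:fixed}, which proves (2).

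Suppose finally that a finite cover of $M$ is homotopy equivalent to a complete manifold with $K\le0$. Then a subgroup $\Gamma_0\le\Gamma$ of some finite index $m$ acts freely on a Hadamard manifold $X$. The induced action of $\Gamma$ on the Hadamard manifold $X^m$ has a fixed point. One of its coordinates is fixed by the infinite group $\Gamma_0$, a contradiction. \qed

\end{document}
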